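\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\Omega}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}

\title[Boundary discontinuities of least area graphs]{Boundary discontinuities of least area graphs over analytic and Gevrey domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

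\begin{document}

\begin{abstract}
We consider the graph of least area over a smooth bounded domain in $\R^n$, with continuous Dirichlet data imposed in the relaxed sense. We determine how large the set of boundary points at which it has no limit can be. In the plane this set is empty for every domain of Gevrey class $2$, and it can have positive length in every Gevrey class $s>2$. For $n\ge3$ it can be non-empty even when the boundary is algebraic and the data are polynomial. For analytic boundaries its dimension is at most $n-3$, and this bound is attained.
\end{abstract}

\maketitle

\section{Introduction}

Let $\W\subset\R^n$, $n\ge2$, be a bounded connected open set with $C^\infty$ boundary, and let $\phi\in C^0(\partial\W)$. The Dirichlet problem for minimal graphs is
\begin{equation}\label{MSE}
\M u:=\dvg\frac{Du}{\sqrt{1+|Du|^2}}=0\ \text{ in }\W,\qquad u=\phi\ \text{ on }\partial\W .
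\end{equation}
We write $H$ for the sum of the principal curvatures of $\partial\W$, with the sign that makes it positive for a ball.

By the theorem of Jenkins and Serrin \cite{JS}, problem \eqref{MSE} is solvable for all $\phi$ exactly when $H\ge0$. On a general domain one works instead with the minimizer $u\in BV(\W)$ of
\begin{equation}\label{F}
\mathcal F_\phi(v)=\int_\W\sqrt{1+|Dv|^2}+\int_{\partial\W}|v-\phi|\,d\Hs^{n-1}.
\end{equation}
This function is bounded, is smooth in $\W$ and satisfies $\M u=0$ \cite{Giu}, but it may miss the boundary data. Our subject is whether it at least extends continuously to the boundary. In other words, we study the set
\[
\D(u)=\Big\{x_0\in\partial\W:\ \lim_{\W\ni x\to x_0}u(x)\text{ does not exist}\Big\}.
\]

Miranda \cite{Mir1} proved that $u$ takes the data continuously wherever $H\ge0$ on an open part of $\partial\W$. Simon \cite{Si76} proved that $u$ is continuous where $H<0$; see \cite{LL,Lin,Bou} for finer results there. Thus only the zeros of $H$ remain. In \cite{Si82} Simon gave a sufficient condition for continuity at such points. He also showed that $\D(u)$ can be non-empty for smooth data on planar domains of class $C^k$, with $k$ arbitrarily large. At the other end of the scale, De Lellis, De Philippis and Figalli \cite{DDF} recently obtained sharp boundary regularity results for planar domains when the boundary and the data are real analytic. Two questions are left, and we know of no earlier answer to either. Where, between $C^k$ and analytic, does continuity break down in the plane? Does analyticity of the boundary give continuity when $n\ge3$?

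We answer both in the Main Theorem (Theorem \ref{main}). Write $G^s$ for the Gevrey class of order $s$. The size of $\D(u)$ is as follows.
\begin{center}
\medskip
\begin{tabular}{l|l|l}
$\partial\W$ & $n=2$ & $n\ge3$\\ \hline
analytic & empty & dimension at most $n-3$\\
$G^s$, $1<s\le2$ & empty & countably $(n-2)$-rectifiable\\
$G^s$, $s>2$ & can have $\Hs^1>0$ & can have $\Hs^{n-1}>0$
\end{tabular}
\medskip
\end{center}
The two upper bounds for $n\ge3$ are attained. The planar analytic entry belongs to the setting of \cite{DDF}, and we do not claim it as new. In all our examples the domain is homeomorphic to a ball. The bad data form an open subset of $C^0(\partial\W)$, so they include polynomials and cannot be removed by a small perturbation.

The exponent $2$ comes from a pointwise criterion. Suppose that $H(x)\ge-\omega(|x-x_0|)$ near $x_0$, where $\omega$ is non-decreasing and
\begin{equation}\label{osgood}
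\int_0^1\log\frac1{\omega(r)}\,dr=\infty .
\end{equation}
Then all continuous data are attained at $x_0$ (Theorem \ref{flat}). No weaker condition on $\omega$ has this property (Theorem \ref{optimal}).

Our starting point is the idea on which Bourni's paper \cite{Bou} is built. One adds to the graph of $u$ the vertical wall in $\partial\W\times\R$ that joins it to the graph of $\phi$. The union is a regular hypersurface, whatever the sign of $H$, and the curvature of $\partial\W$ appears as a source term in its equation. Away from the graph of $\phi$ this point of view goes back to Lau and Lin \cite{LL}, and it rests on the theory of minimal boundaries with obstacles \cite{Mir2}. We apply it at the zeros of $H$. A point of $\D(u)$ then gives a vertical segment in the free boundary of an obstacle problem whose right-hand side vanishes on that segment. In Section \ref{sec:cont} we give conditions that exclude such a segment. In Section \ref{sec:height} we give conditions that force one.

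Several other ideas have precedents. Condition \eqref{osgood} plays the role of V\'azquez's condition for the strong maximum principle \cite{Vaz}. Lemma \ref{onesided} is a direct use of Hopf's lemma, in the spirit of the sufficient condition in \cite{Si82}, and we claim no novelty for it. The proof of Theorem \ref{concave} is related to the monotonicity arguments for the obstacle problem in \cite{Alt,Caf}. Theorem \ref{height} extends the classical non-existence estimates \cite{Finn,JS} to points where the curvature degenerates.

\section{The graph and its wall}\label{sec:wall}

\subsection*{Notation and Definitions}
We write $x=(y,z)\in\R^{n-1}\times\R$ for points of $\R^n$ and $X=(x,t)$ for points of $\R^{n+1}$. We also write $Y=(y,t)\in\R^n$. A function of $y$ is regarded as a function of $Y$ when convenient. The letters $c$ and $C$ denote positive constants that may change from line to line. We put
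\[
a^{ij}(p)=\delta_{ij}-\frac{p_ip_j}{1+|p|^2},\qquad\text{so that}\qquad \sqrt{1+|Dv|^2}\,\M v=a^{ij}(Dv)D_{ij}v .
\]
The upper and lower limits of $u(x)$ as $x\to x_0\in\partial\W$ are denoted by $u^*(x_0)$ and $u_*(x_0)$.

Cartesian coordinates are \emph{adapted} at $x_0\in\partial\W$ if $x_0=0$ and $\W=\{z>\psi(y)\}$ near $0$, with $\psi(0)=0$ and $D\psi(0)=0$. We then write $H(y)=\M\psi(y)$ for the mean curvature at $(y,\psi(y))$.

\begin{definition}
Let $s\ge1$. A smooth function $f$ is of class $G^s$ if on each compact set $|D^kf|\le C^{k+1}(k!)^s$ for some $C$ and all $k$. The boundary $\partial\W$ is of class $G^s$ if it is locally the graph of such a function.
\end{definition}

Thus $G^1$ is the analytic class. Each class $G^s$ is closed under differentiation, products and composition, and the implicit function theorem holds in it \cite{Kom}. In particular $H$ is of class $G^s$ when $\partial\W$ is.

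\begin{rmk}\label{comparison}
Two minimizers of \eqref{F} differ by a constant. Both attain the data on the non-empty set $\{H>0\}$ \cite{Mir1}, so the minimizer is unique. If $\phi_1\le\phi_2$, the corresponding minimizers satisfy
\[
\mathcal F_{\phi_1}(\min\{u_1,u_2\})+\mathcal F_{\phi_2}(\max\{u_1,u_2\})\le\mathcal F_{\phi_1}(u_1)+\mathcal F_{\phi_2}(u_2),
\]
and uniqueness gives $u_1\le u_2$. Hence, for arbitrary continuous data,
\[
\sup_\W|u_1-u_2|\le\sup_{\partial\W}|\phi_1-\phi_2| .
\]
So the existence of a limit at $x_0$, and the attainment of the data at $x_0$, need only be proved for smooth $\phi$.
\end{rmk}

\subsection*{The completed graph}
In the rest of this section $\phi$ is smooth. We use the following case of Bourni's theorem.

\begin{theorem}[{\cite[Theorem 4.2]{Bou}}]\label{bourni}
Let $\alpha\in(0,1)$. Let $T$ be the sum of the current of $\graph u$ and the multiplicity one current in $\partial\W\times\R$ for which $\partial T=[\![\graph\phi]\!]$. Then $\spt T$ is a $C^{1,\alpha}$ hypersurface with boundary $\graph\phi$. Moreover $T$ minimizes mass among the integral currents that have the same boundary and are supported in $\ov\W\times\R$.
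\end{theorem}

Consider the open set $E$ and the closed set $V$ given by
\[
E=\{(x,t)\in\W\times\R:\ t<u(x)\},\qquad V=\{(x,t)\in\partial\W\times\R:\ t\le\phi(x)\}.
\]
Outside $V$ we have $T=\pm\partial[\![E]\!]$ and $\spt T=\partial E$. Hence $\partial E\setminus V$ is a $C^{1,\alpha}$ hypersurface without boundary. Also, for every bounded open set $U$ disjoint from $V$,
\begin{equation}\label{minimal}
P(E,U)\le P(E',U)\qquad\text{if }E'\subset\W\times\R\text{ and }E\triangle E'\Subset U,
\end{equation}
where $P$ denotes perimeter.

\begin{lemma}\label{maxprinciple}
Let $\Phi=\Phi(y,t)$ be of class $C^2$, in any Cartesian coordinates $(y,z)$. If the restriction of $z+\Phi(y,t)$ to $\ov E$ has a local maximum at $X_1=(y_1,z_1,t_1)\notin V$, then $\M\Phi(y_1,t_1)\le0$.
\end{lemma}

\begin{proof}
Suppose that $\M\Phi(y_1,t_1)>0$. Put $\Xi=z+\Phi-|X-X_1|^4$ and $\xi=D\Xi/|D\Xi|$. In a small ball $B$ about $X_1$, disjoint from $V$, we have $\dvg\xi>0$, and $X_1$ is the strict maximum point of $\Xi$ on $\ov E\cap\ov B$.

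For $a$ slightly less than $\Xi(X_1)$, the set $A=E\cap B\cap\{\Xi>a\}$ is open, non-empty and compactly contained in $B$. For almost every such $a$ the divergence theorem gives
\[
0<\int_A\dvg\xi\le P(E,B\cap\{\Xi>a\})-\Hs^n(E\cap B\cap\{\Xi=a\}).
\]
The right-hand side equals $P(E,B)-P(E\setminus A,B)$. This contradicts \eqref{minimal}.
\end{proof}

\begin{lemma}\label{wall}
Let $x_0\in\partial\W$ and suppose that $\phi(x_0)<t_0<t^*:=u^*(x_0)$. In adapted coordinates there are $r_0,h>0$, $t_1>t^*$ and a $C^{1,\alpha}$ function $W$ on $\Q=\{|y|<r_0\}\times(t_0,t_1)$ such that
\[
E\cap\{(y,t)\in\Q,\ |z|<h\}=\{(y,t)\in\Q,\ W(y,t)<z<h\}.
\]
The function $w=W-\psi$ has the following properties.
\begin{enumerate}
\item[(i)] $w\ge0$. Moreover $w(0,t)=0$ for $t\le t^*$, and $w(0,t)>0$ for $t>t^*$.
\item[(ii)] $w_t\ge0$ in $\Q$. In $\{w>0\}$ the function $W$ is smooth, $\M W=0$ and $w_t>0$.
\item[(iii)] There is a uniformly elliptic operator $L=\dvg(A\,D\,\cdot\,)$ with continuous coefficients such that $Lw=\M W-H$ and, weakly in $\Q$,
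\begin{equation}\label{obstacle}
-H\,1_{\{w>0\}}\le Lw\le-H .
\end{equation}
In particular $|Lw|\le|H|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The point $(x_0,t)$ belongs to $\partial E$ exactly when $t\le t^*$. The compact segment $\{x_0\}\times[t_0,t^*]$ is disjoint from $V$, so near this segment $\partial E$ is a $C^{1,\alpha}$ hypersurface. It lies in $\ov\W\times\R$, so its tangent plane along the segment is $\{z=0\}$. Hence in a thin box around the segment it is the graph $z=W(y,t)$ of a function with bounded gradient. The part of the box below the graph contains points outside $\ov\W\times\R$, so $E$ is the part above it. This proves (i).

The set $E$ is mapped into itself by downward translations in $t$, so $w_t\ge0$. Where $w>0$ we have $u(y,W(y,t))=t$, and so $u_zW_t=1$. This proves (ii).

For (iii) let $\mathcal A(p)=\sqrt{1+|p|^2}$ and $A=\int_0^1D^2\mathcal A(D\psi+\tau Dw)\,d\tau$. Then $Lw=\M W-\M\psi$. Let $\zeta\in C^1_c(\Q)$ be non-negative. Using the region above $W+\e\zeta$ in \eqref{minimal} gives $\M W\le0$, which is the second inequality in \eqref{obstacle}.

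Next test the equation $Lw=-H$, valid in $\{w>0\}$, with $\zeta\min\{(w-\e)_+/\e,1\}$. The term containing $ADw\cdot Dw$ is non-negative, and $Dw=0$ on $\{w=0\}$. Letting $\e\to0$ we get
\[
\int ADw\cdot D\zeta\le\int_{\{w>0\}}H\zeta ,
\]
which is the first inequality in \eqref{obstacle}.
\end{proof}

We will use two forms of the Harnack inequality \cite[Theorems 8.17 and 8.18]{GT}. If $Lw\le M$ in a ball $B_{8r}\subset\Q$, with $M\ge0$, then
\begin{equation}\label{weakH}
\inf_{B_{2r}}w\ge c_1\inf_{B_r}w-C_1r^2M,\qquad c_1\in(0,1).
\end{equation}
If $|Lw|\le M$ in a ball $B_{4r}\subset\Q$, then
\begin{equation}\label{fullH}
\sup_{B_r}w\le C_2\Big(\inf_{B_r}w+r^2M\Big).
\end{equation}

\section{Three criteria for continuity}\label{sec:cont}

The results of this section hold for all continuous data. By Remark \ref{comparison} we assume in the proofs that $\phi$ is smooth. We also use freely that $-u$ is the minimizer for $-\phi$.

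\subsection*{Points at which the data are attained}

\begin{theorem}\label{flat}
Let $\omega\ge0$ be non-decreasing and satisfy \eqref{osgood}. If $H(x)\ge-\omega(|x-x_0|)$ for $x\in\partial\W$ near $x_0$, then $u(x)\to\phi(x_0)$ as $x\to x_0$.
\end{theorem}

\begin{proof}
It is enough to exclude that $t^*=u^*(x_0)>\phi(x_0)$. Suppose this holds, and apply Lemma \ref{wall}. After shrinking $r_0$ we have $Lw\le\omega(2|y|)$.

Fix $\tau_0\in(t^*,t_1)$. Choose $b>0$ and a small $\bar r>0$ with the following properties:
\begin{itemize}
\item $w\ge b$ on $B_{\bar r}(0,\tau_0)$;
\item $C_1\bar r^2\le c_1/2$;
\item $B_{8\bar r}(0,t)\subset\Q$ for all $t\in[t^*,\tau_0]$.
\end{itemize}
For $j\ge0$ put
\[
b_j=(c_1/2)^jb,\qquad \varrho_j=\tfrac12\sup\{r\in(0,\bar r]:\ \omega(16r)\le b_j\},\qquad \tau_{j+1}=\tau_j-\varrho_j,
\]
where $\sup\emptyset=0$. The $\varrho_j$ are non-increasing. By the layer cake formula and \eqref{osgood},
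\[
2\log(2/c_1)\sum_j\varrho_j\ge\int_0^{\bar r}\log^+\frac b{\omega(16r)}\,dr=\infty .
\]
Thus all $\varrho_j$ are positive, $\omega(16\varrho_j)\le b_j$, and $\tau_j\to-\infty$.

Suppose that $\tau_j>t^*$ and $w\ge b_j$ on $B_{\varrho_j}(0,\tau_j)$, as is the case for $j=0$. Then \eqref{weakH} gives
\[
w\ge c_1b_j-C_1\bar r^2b_j\ge b_{j+1}\quad\text{on }B_{2\varrho_j}(0,\tau_j)\supset B_{\varrho_{j+1}}(0,\tau_{j+1}).
\]
For the first $j$ with $\tau_j\le t^*$ we therefore have $w(0,\tau_j)>0$. This contradicts Lemma \ref{wall}(i).
\end{proof}

\begin{lemma}\label{onesided}
Suppose that, in adapted coordinates at $x_0$, we have $H\ge0$ on an open ball $B'\subset\R^{n-1}$ with $0\in\partial B'$. Then $u(x)\to\phi(x_0)$ as $x\to x_0$.
\end{lemma}

\begin{proof}
Suppose again that $t^*>\phi(x_0)$. Shrink $B'$ so that $U=B'\times(t_0,t_1)\subset\Q$. In $U$ we have $Lw\le0$, and $w\not\equiv0$ by Lemma \ref{wall}(i). Hence $w>0$ in $U$.

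So $W$ is smooth in $U$, and
\[
a^{ij}(DW)D_{ij}w=-a^{ij}(DW)D_{ij}\psi\le-\sqrt{1+|D\psi|^2}\,H+C|Dw|\le C|Dw| .
\]
Hopf's lemma gives $Dw(0,t)\ne0$ for $t\in(t_0,t^*)$. But $(0,t)$ is an interior minimum point of the $C^1$ function $w$ in $\Q$, a contradiction.
\end{proof}

\subsection*{Points of finite type at which the curvature is non-positive}
At these points the data need not be attained. We show that the surface leaves the wall fast enough to exclude a vertical segment in the free boundary.

\begin{theorem}\label{concave}
Suppose that $H\le0$ near $x_0$ and that $H$ does not vanish to infinite order at $x_0$. Then $x_0\notin\D(u)$.
\end{theorem}

\begin{proof}
Suppose that $u_*(x_0)<u^*(x_0)=t^*$. Changing the sign of $u$ if necessary, we may assume that $t^*>\phi(x_0)$. Apply Lemma \ref{wall} with $t_0>\max\{u_*(x_0),\phi(x_0)\}$. There are points $(y_i,z_i)\to0$ in $\W$ with $u(y_i,z_i)<t_0$. For large $i$ they satisfy
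\begin{equation}\label{yi}
w(y_i,t)\ge z_i-\psi(y_i)>0\qquad\text{for all }t\in(t_0,t_1).
\end{equation}
Fix $\bar t\in(t_0,t^*)$ and let $Y_0=(0,\bar t)$. We will find $\e,r,c>0$ such that
\begin{equation}\label{key}
w_t\ge c\,w^{1-\e}\qquad\text{in }B_r(Y_0).
\end{equation}
By \eqref{yi} we can integrate this over $[\bar t-r/2,\bar t\,]$ at $y=y_i$, and we obtain $w(y_i,\bar t)^\e\ge c\e r/2$. Since $w(y_i,\bar t)\to w(0,\bar t)=0$, this is a contradiction. It remains to prove \eqref{key}.

\smallskip
\emph{Step 1: two differential inequalities.} Let $f=-H\ge0$, and choose $k\ge0$ with $D^kf(0)\ne0$. Over $\{w>0\}$ the graph $M$ of $W$ is minimal, and its Laplace--Beltrami operator is $\Lc=a^{ij}(DW)D_{ij}$. The function
\[
v=\frac{W_t}{\sqrt{1+|DW|^2}}
\]
is continuous and non-negative in $\Q$, and positive in $\{w>0\}$. Up to sign it is a component of the unit normal $\nu$ of $M$. The Jacobi equation therefore gives $\Lc v\le0$ in $\{w>0\}$.

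Let $d$ be the distance to $\partial\W\times\R$, restricted to $M$. Minimality gives $\Lc d=\Delta d-D^2d(\nu,\nu)$. By \cite[Lemma 14.17]{GT} and the smoothness of $H$, we have $\Delta d\ge f(y)-Cw$. Since $D^2d\,Dd=0$, we also have
\[
|D^2d(\nu,\nu)|\le C\big(1-(\nu\cdot Dd)^2\big)=C|\nabla^Md|^2 .
\]
Put $\rho=d+Kd^2$. Then $\Lc\rho=(1+2Kd)\Lc d+2K|\nabla^Md|^2$. Fix $K$ large and then $r$ small. On $B:=\ov{B_{2r}(Y_0)}$ we obtain
\begin{equation}\label{rho}
\tfrac12w\le\rho\le2w,\qquad\text{and}\qquad \Lc\rho\ge f-C\rho\ \text{ where }w>0 .
\end{equation}
We also take $r$ so small that Lemma \ref{finitetype} applies at all points of $B$.

\smallskip
\emph{Step 2: a maximum point.} Let $N=k+3$. Let $\e\in(0,1/2]$ be a number to be fixed below. We claim that $\rho^{1-\e}\le\Lambda v$ in $B_r(Y_0)$ if $\Lambda$ is large. This implies \eqref{key}.

Suppose that the claim fails at a point $\bar Y\in B_r(Y_0)$. Then
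\[
m=\max_B\big(\rho^{1-\e}-\Lambda v-|Y-\bar Y|^N\big)>0 .
\]
Let $Y_1=(\hat y,\hat t)$ be a maximum point, and let $\beta=\rho(Y_1)>0$. Then
\[
\Lambda v(Y_1)<\beta^{1-\e},\qquad |Y_1-\bar Y|<\beta^{(1-\e)/N}.
\]
For each $\beta_0>0$, the function $v$ has a positive lower bound on $B\cap\{\rho\ge\beta_0\}$. Hence $\beta\to0$ as $\Lambda\to\infty$, uniformly in $\bar Y$.

\smallskip
\emph{Step 3: the natural scale.} Let $f_\ell=\sup\{f(y):|y-\hat y|\le4\ell\}$ and $\kappa=1/(4C_2)$. By Lemma \ref{finitetype} we have $f_\ell\ge\theta\ell^k$. So for large $\Lambda$ there is $\ell>0$ with
\begin{equation}\label{ell}
\ell^2f_\ell=\kappa\beta,\qquad \ell\le C\beta^{1/(k+2)},\qquad B_{4\ell}(Y_1)\subset B .
\end{equation}
By \eqref{fullH} and \eqref{rho} we have $\beta/C\le\rho\le C\beta$ on $B_\ell(Y_1)$. In particular $w>0$ there, and
\[
|\beta^\e\rho^{1-\e}-\rho|\le C_3\e\beta\qquad\text{on }B_\ell(Y_1),
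\]
with $C_3$ independent of $\e$ and $\Lambda$. By the definition of $m$, the function
\[
q=\beta^\e\big(m+\Lambda v+|Y-\bar Y|^N\big)-\rho+C_3\e\beta
\]
is non-negative on $B_\ell(Y_1)$, and $q(Y_1)=C_3\e\beta$. By Step 1,
\[
\Lc q\le-f+C\beta+C\beta^\e\big(\beta^{(1-\e)/N}+\ell\big)^{N-2}.
\]

Now rescale by setting $\tilde q(Y)=q(Y_1+\ell Y)/\beta$ on $B_1$, and write $\tilde\Lc$ for the rescaled operator. By \eqref{ell} and Lemma \ref{finitetype}, there is a point $P$ with $|P|\le1/4$ such that
\[
\tilde\Lc\tilde q\le e-\theta\kappa\,1_{B_\theta(P)},\qquad e=C\big(\ell^2+\ell^2\beta^{-2(1-\e)/N}+\ell^N\beta^{\e-1}\big).
\]
Since $N>k+2$, \eqref{ell} shows that $e\to0$ as $\Lambda\to\infty$. Lemma \ref{bump}(ii) gives
\[
C_3\e=\tilde q(0)\ge c_2-Ce,
\]
where $c_2>0$ is independent of $\e$ and $\Lambda$. If we fix $\e<c_2/C_3$, this is impossible for large $\Lambda$. The claim follows.
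\end{proof}

\section{A height estimate at degenerate points}\label{sec:height}

In this section we bound $u$ outside a convex set, independently of the data inside that set. The curvature of the convex set is allowed to vanish, even on a set of positive measure.

\begin{definition}\label{thick}
A continuous function $f\ge0$ on $\R^{n-1}$ is \emph{thick} if there are numbers $\delta_j,\theta_j\in(0,1]$, defined for all large integers $j$, with the following properties.
\begin{enumerate}
\item[(i)] Every ball of radius $\delta_j$ contains a ball of radius $\theta_j\delta_j$ on which $f\ge e^{-j}$.
\item[(ii)] $\theta_j\delta_j\ge e^{-j/4}$, and $\sum_j\delta_j\theta_j^{-N}<\infty$ for every $N$.
\end{enumerate}
\end{definition}

A thick function of the first coordinate $y_1$ is also thick as a function of $y$. For example, $6y_1^2$ is thick, with $\delta_j=j^{-2}$ and $\theta_j=1/4$.

\begin{theorem}\label{height}
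Let $F\in C^2(\R^{n-1})$ be convex, with $\Delta F$ thick, and put $G(y,z)=z+F(y)$. Let $\ov\W\subset B_R(0)$, $R\ge1$. There is $C_0=C_0(n,F,R)$ such that
\[
\phi\le0\ \text{ on }\partial\W\cap\{G>0\}\quad\Longrightarrow\quad u\le C_0\ \text{ in }\W\cap\{G>0\}.
\]
\end{theorem}

\begin{proof}
By Remark \ref{comparison} we may approximate $\phi$ from below and assume that it is smooth. A point with $G>0$ and $t>0$ does not belong to $V$, so Lemma \ref{maxprinciple} applies there. For $\sigma>0$ put
\[
\mu(\sigma)=\sup\big(\{0\}\cup\{t:\ (x,t)\in\ov E,\ G(x)\ge\sigma\}\big).
\]
This is finite and non-increasing in $\sigma$. We must bound it independently of $\sigma$ and $\phi$.

Choose $\lambda>0$ so that the eigenvalues of $a^{ij}(p)$ lie in $[\lambda,1]$ whenever $|p|\le2+\sup_{|y|\le R}|DF|$. Fix $m\ge n/\lambda$. Let $j_0$ be a large integer depending only on $n$, $F$ and $R$, and let $\sigma_0=e^{-2j_0}$.

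\smallskip
\emph{Step 1: a bound for $\mu(\sigma_0)$.} Let $\Gamma=1+\sup_{B_R}|G|$ and
\[
\Phi(y,t)=F(y)+\frac{\sigma_0}{2R^2}|y|^2-\Gamma\,(1-t/\tau)_+^3 .
\]
If $\tau=\tau(n,F,R)$ is large, then for $|y|\le R$ and $t\ge0$ we have
\[
a^{ij}(D\Phi)D_{ij}\Phi\ge\lambda\sigma_0R^{-2}-6\Gamma\tau^{-2}>0 .
\]
Suppose that the maximum of $z+\Phi$ on the compact set $\ov E\cap\{t\ge0\}$ exceeded $\sigma_0/2$. It would then be attained at a point with $G>0$ and $t>0$, contrary to Lemma \ref{maxprinciple}. Hence $G\le\sigma_0/2$ on $\ov E\cap\{t\ge\tau\}$, and $\mu(\sigma_0)\le\tau$.

\smallskip
\emph{Step 2: improvement.} Let $j\ge j_0$ and $0<\sigma\le e^{-2j}$. Write $\delta=\delta_j$ and $\theta=\theta_j$. We claim that
\begin{equation}\label{step}
\mu\big((1-2^{-m-2}\theta^{2m})\sigma\big)\le\mu(\sigma)+4\delta .
\end{equation}
Fix $\hat y\in\R^{n-1}$. Choose a ball $B_{\theta\delta}(\bar y)\subset B_\delta(\hat y)$ on which $\Delta F\ge e^{-j}$. Put
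\[
\hat t=\mu(\sigma)+4\delta,\quad P=(\bar y,\hat t),\quad \eta(Y)=\Big(1+\frac{|Y-P|^2}{\theta^2\delta^2}\Big)^{-m},\quad \Phi=F+\frac\sigma2\eta .
\]
By Definition \ref{thick}(ii) and Lemma \ref{bump}(i), we have $\sigma|D\eta|\le1$ and $\sigma|D^2\eta|\le Ce^{-3j/2}$.

We check that $\M\Phi>0$ for $|y|\le R$. Where $|Y-P|\ge\theta\delta$, this follows from Lemma \ref{bump}(i) and the convexity of $F$. Where $|Y-P|<\theta\delta$,
\[
a^{ij}(D\Phi)D_{ij}\Phi\ge\lambda e^{-j}-Ce^{-3j/2}>0 .
\]

On the compact set $A=\ov E\cap\{|Y-P|\le3\delta\}$ we have $t>\mu(\sigma)\ge0$, and so $G<\sigma$. Let $\eta_3$ be the value of $\eta$ on $\{|Y-P|=3\delta\}$. Then
\begin{equation}\label{onA}
z+\Phi=G+\tfrac\sigma2\eta<\sigma+\tfrac\sigma2\eta_3\qquad\text{on }A .
\end{equation}
Indeed, otherwise we would have $\eta>\eta_3$ and $G\ge\sigma/2$ at a maximum point of $z+\Phi$ on $A$. This point would be a local maximum point on $\ov E$, contrary to Lemma \ref{maxprinciple}.

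At $Y=(\hat y,\hat t)$ we have $|Y-P|\le\delta$, and so
\[
\eta-\eta_3\ge(1+\theta^{-2})^{-m}-(1+9\theta^{-2})^{-m}\ge2^{-m-1}\theta^{2m}.
\]
Since $\hat y$ was arbitrary, \eqref{onA} gives $G<(1-2^{-m-2}\theta^{2m})\sigma$ on $\ov E\cap\{t=\hat t\}$. The same bound holds on $\ov E\cap\{t\ge\hat t\}$, because downward translations map $\ov E$ into itself. This proves \eqref{step}.

\smallskip
\emph{Step 3: summation.} Applying \eqref{step} at most $C\theta_j^{-2m}$ times, we get
\[
\mu(e^{-2j-2})\le\mu(e^{-2j})+C\delta_j\theta_j^{-2m}.
\]
The theorem follows by summing over $j\ge j_0$.
\end{proof}

\begin{cor}\label{criterion}
Let $F$ be as in Theorem \ref{height}. Let $p\ge F$ be smooth in a neighborhood of a non-empty compact set $Z'\subset\{p=F\}$, and let $Z=\{(y,-p(y)):y\in Z'\}$. Suppose that $\W$ coincides with $\{z>-p(y)\}$ near $Z$. Then there is a non-empty open set of data in $C^0(\partial\W)$ for which $u_*<\phi$ on $Z$.

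If in addition $Z$ lies in the closure of $\{H>0\}$, then $Z\subset\D(u)$ for all these data.
\end{cor}

\begin{proof}
Near $Z$ we have $G\le0$ on $\partial\W$. Hence the closure $Z_1$ of $\partial\W\cap\{G>0\}$ is disjoint from $Z$. Take the data with $\phi<0$ on $Z_1$ and $\phi>C_0$ on $Z$.

If $x_0=(y_0,z_0)\in Z$, then $(y_0,z_0+\e)\in\W\cap\{G>0\}$ for small $\e>0$. Theorem \ref{height} gives $u_*(x_0)\le C_0<\phi(x_0)$. The data are attained at all points where $H>0$. If such points accumulate at $x_0$, then $u^*(x_0)\ge\phi(x_0)$.
\end{proof}

\section{Main Theorem and examples}\label{sec:main}

\begin{theorem}[Main Theorem]\label{main}
Let $\W\subset\R^n$ be a smooth bounded domain, let $\phi\in C^0(\partial\W)$, and let $u$ minimize \eqref{F}.
\begin{enumerate}
\item[(1)] Suppose that $\partial\W$ is analytic. Then $\D(u)$ is contained in a compact semianalytic set of dimension at most $n-3$ which depends only on $\W$. In particular $\D(u)$ is finite if $n=3$.
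\item[(2)] Suppose that $\partial\W$ is of class $G^2$. If $n=2$, then $u$ extends continuously to $\ov\W$. If $n\ge3$, then $\D(u)$ is contained in a countable union of smooth $(n-2)$-dimensional submanifolds.
\end{enumerate}
These statements are optimal. In each of the following cases there are a domain $\W\subset\R^n$, homeomorphic to a ball, and a non-empty open set of data in $C^0(\partial\W)$ with the stated properties.
\begin{enumerate}
\item[(a)] For $n\ge3$: $\partial\W$ is a non-singular real algebraic hypersurface, and $\D(u)$ contains a round sphere of dimension $n-3$.
\item[(b)] For $n\ge3$ and $s>1$: $\partial\W$ is of class $G^s$, and $\Hs^{n-2}(\D(u))>0$.
\item[(c)] For $n\ge2$ and $s>2$: $\partial\W$ is of class $G^s$, and $\Hs^{n-1}(\D(u))>0$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \emph{(1)} and \emph{(2)}]
By Theorems \ref{flat} and \ref{concave}, $\D(u)\subset\{H=0\}$. We first record a consequence of Section \ref{sec:cont}.

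\smallskip
$(*)$\quad \emph{If $H$ vanishes to finite order at $x_0$, and $\{H=0\}$ is a smooth hypersurface of $\partial\W$ near $x_0$, then $x_0\notin\D(u)$.}

\smallskip\noindent
Indeed, $H$ has a constant sign on each side of this hypersurface. If one of the two signs is positive, Lemma \ref{onesided} applies. If both are negative, Theorem \ref{concave} applies.

Let $\partial\W$ be analytic. No component of $\partial\W$ is minimal, since each is compact. Hence $H$ vanishes to finite order everywhere, and $\{H=0\}$ is a compact analytic set of dimension at most $n-2$. It has a finite semianalytic stratification by analytic submanifolds, in which the frontier of each stratum is a union of strata of lower dimension \cite[\S2]{BM}. The union of the strata of dimension at most $n-3$ is compact. At all other zeros of $H$ we can apply $(*)$. This proves (1).

Now let $\partial\W$ be of class $G^2$. Suppose that $H$ vanishes to infinite order at $x_0$. In adapted coordinates, Taylor's formula gives
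\[
|H(y)|\le C(C|y|)^kk!\le C(Ck|y|)^k\qquad\text{for every }k .
\]
Taking $k=\lfloor(eC|y|)^{-1}\rfloor$, we get $|H(y)|\le C'e^{-c/|y|}$. Since $\int_0^1dr/r=\infty$, Theorem \ref{flat} shows that $x_0\notin\D(u)$.

Hence $\D(u)$ consists of zeros of $H$ of finite order. If $n=2$, such zeros are isolated and $(*)$ applies. If $n\ge3$, at a zero of order $k$ some derivative of $H$ of order $k-1$, taken in a local chart, vanishes and has non-zero gradient. So these zeros lie in countably many smooth hypersurfaces of $\partial\W$. This proves (2).
\end{proof}

\begin{proof}[Proof of \emph{(a)}, \emph{(b)} and \emph{(c)}]
In each case we apply Corollary \ref{criterion}. For $s>1$ let $\gamma=1/(s-1)$, and take $e_\gamma$, $K$ and $f$ from Lemma \ref{cantor}. Given a smooth function $p$ on $\R^{n-1}$, put
\begin{equation}\label{shear}
\W_p=\big\{(y,z):\ (z+p(y)-1)^2+2e_\gamma(|y|^2-n^2)<1\big\}.
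\end{equation}
This is a smooth bounded domain homeomorphic to a ball. Its boundary is of class $G^s$ if $p$ is. It coincides with $\{z>-p(y)\}$ near the part of the graph of $-p$ that lies over $\{|y|<n\}$.

\smallskip
\emph{Case} (c). Here $\gamma<1$, so $f$ is thick. Let $F=F(y_1)$ satisfy $F''=f$, and take
\[
p=F(y_1)+f(y_1),\qquad Z'=K\times[0,1]^{n-2},\qquad \W=\W_p .
\]
Then $p\ge F$, with equality on $Z'$. On the graph of $-p$, the curvature $H$ has the sign of $-p''=-f-f''$. By Lemma \ref{cantor}(i), this is positive at points that accumulate at every point of $Z'$. Hence $Z\subset\D(u)$, and $\Hs^{n-1}(Z)>0$.

\smallskip
\emph{A computation for} (a) \emph{and} (b). Write $y=(y_1,y')$ with $y'\in\R^{n-2}$, and let $F=y_1^4/2$. For a smooth function $g=g(y')\ge0$ put
\[
p_0=y_1^4-y_1^2g+g^2\ge\tfrac34y_1^4 .
\]
Let $Z'$ be a compact subset of $\{y_1=0,\ g=0\}$. Let $p=bp_0$, where $b$ is smooth and $b\ge3/4$ near $Z'$. Then $p\ge F$ near $Z'$, with equality on $Z'$.

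Suppose that each point of $Z'$ is the limit of a sequence $(0,y'_i)$ along which
\begin{equation}\label{og}
g>0\qquad\text{and}\qquad |Dg|^2+g|D^2g|=o(g).
\end{equation}
At these points
\[
p_0=g^2,\qquad Dp_0=2gDg,\qquad D^2p_0=-2g\,e_1\otimes e_1+2Dg\otimes Dg+2gD^2g .
\]
Hence $Dp\to0$ and $D^2p=-2bg\,e_1\otimes e_1+o(g)$. It follows that
\[
\M(-p)=(2b+o(1))\,g>0
\]
for large $i$. So Corollary \ref{criterion} gives $Z\subset\D(u)$, for any $\W$ that coincides with $\{z>-p\}$ near $Z$.

\smallskip
\emph{Case} (b). Take $g=f(y_2)$, $b=1$, $Z'=\{0\}\times K\times[0,1]^{n-3}$ and $\W=\W_p$. Condition \eqref{og} follows from Lemma \ref{cantor}(i), and $\Hs^{n-2}(Z)>0$.

\smallskip
\emph{Case} (a). Take $g=(|y'|^2-1)^4$ and $Z'=\{y_1=0,\ |y'|=1\}$. Then \eqref{og} holds along every sequence with $|y'_i|\to1$ and $|y_i'|\ne1$. For a large number $R$ put
\[
q(y)=p_0(y)\Big(1-\frac{|y|^2}{R^2}\Big),\qquad \W=\{(y,z):\ z^2-z<q(y)\}.
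\]
Thus $\W=\{(z-\frac12)^2<q+\frac14\}$.

We have $p_0\ge\frac12(y_1^4+g^2)$. So $p_0\to\infty$ as $|y|\to\infty$, and $|y\cdot Dp_0|\le Cp_0$ for large $|y|$. Where $q=-1/4$ we have $|y|>R$, and for large $R$
\[
y\cdot Dq=-\frac{2|y|^2}{R^2}\,p_0-\frac{y\cdot Dp_0}{4p_0}<0 .
\]
Hence $\{q>-1/4\}$ is a bounded, strictly star-shaped domain. It follows that $\W$ is homeomorphic to a ball, and that the gradient of the polynomial $z^2-z-q$ does not vanish on $\partial\W$.

Near $Z=Z'\times\{0\}$, the domain $\W$ is $\{z>-bp_0\}$ with
\[
b=\frac{1-|y|^2/R^2}{\frac12+\sqrt{\frac14+q}} .
\]
On $Z'$ we have $b=1-R^{-2}>3/4$. So the computation above applies, and $\D(u)$ contains the sphere $Z$.
\end{proof}

\subsection*{Optimality of the integral condition}

\begin{theorem}\label{optimal}
Let $\omega>0$ be non-decreasing on $(0,1]$, and suppose that \eqref{osgood} fails. Then in every dimension $n\ge2$ there are a smooth bounded domain $\W$ with $0\in\partial\W$ and polynomial data $\phi$ such that $H(x)\ge-\omega(|x|)$ near $0$ and $u_*(0)<\phi(0)$.
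\end{theorem}

\begin{proof}
For $i\ge0$ let $a_i=\frac14\,2^{-i^2}\min\{1,\omega(2^{-i-2})\}$. This sequence decreases to $0$, and $\sum_i2^{-i}\log(1/a_i)<\infty$.

Choose smooth functions $\chi,\chi_0:\R\to[0,1]$ as follows. The function $\chi$ is supported in $\{\frac14\le|\xi|\le2\}$ and equals $1$ on $\{\frac12\le|\xi|\le1\}$. The function $\chi_0$ vanishes for $|\xi|\le\frac12$ and equals $1$ for $|\xi|\ge1$. Then
\[
f(\xi)=\chi_0(\xi)+\sum_{i\ge0}a_i\chi(2^i\xi)
\]
is smooth. It satisfies $f(\xi)\le\omega(|\xi|)$ for $0<|\xi|\le\frac12$, and $f\ge a_i$ on $\{|\xi|\ge2^{-i-1}\}$.

Let $i(j)$ be the largest $i$ with $a_i\ge e^{-j}$. If $i(j)=i$, then $j<\log(1/a_{i+1})$. Hence $\sum_j2^{-i(j)}<\infty$. It follows that $f$ is thick, with $\delta_j=2^{-i(j)}+j^{-2}$ and $\theta_j=1/4$.

Let $F=F(y_1)$ satisfy $F''=f$ and $F(0)=F'(0)=0$. Take $\W=\W_F$ as in \eqref{shear}, with any $\gamma>0$. Near $0$ we have $H\ge-f(y_1)\ge-\omega(|x|)$. Now apply Corollary \ref{criterion} with $p=F$ and $Z'=\{0\}$, and use the density of polynomials in $C^0(\partial\W)$.
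\end{proof}

\begin{rmk}
The simplest local model in $\R^3$ is
\[
\W=\{z>-y_1^4+y_1^2y_2^4-y_2^8\},
\]
which corresponds to $g=y_2^4$. Every smooth bounded domain that agrees with it near $0$ carries polynomial data with $0\in\D(u)$. The leading Taylor term of $H$ at $0$ is $-12y_1^2$. So in Theorem \ref{concave} it is not enough to assume that the leading term of $H$ is non-positive.
\end{rmk}

\appendix

\section{Technical Lemmas}

\begin{lemma}\label{bump}
Let $a^{ij}$ be a symmetric matrix field on $\R^n$ with eigenvalues in $[\lambda,1]$, and let $m\ge n/\lambda$.
\begin{enumerate}
\item[(i)] The function $\eta(Y)=(1+|Y-P|^2/r^2)^{-m}$ satisfies $r|D\eta|+r^2|D^2\eta|\le C(n,m)$. Moreover $a^{ij}D_{ij}\eta>0$ where $|Y-P|\ge r$.
\item[(ii)] Let $|P|\le1/4$, $\theta\in(0,1/4]$, $c_0>0$ and $e\ge0$. Suppose that $q\in C^2(B_1)\cap C^0(\ov B_1)$ is non-negative and that $a^{ij}D_{ij}q\le e-c_01_{B_\theta(P)}$. Then $q(0)\ge c-e/(2n\lambda)$, where $c=c(n,\lambda,\theta,c_0)>0$.
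\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may take $P=0$ and $r=1$. The bounds on the derivatives are clear, and
\[
a^{ij}D_{ij}\eta\ge2m(1+|Y|^2)^{-m-2}\big(2(m+1)\lambda|Y|^2-n(1+|Y|^2)\big).
\]
This is positive for $|Y|\ge1$.

For (ii) take $\eta$ with $r=\theta$. Choose $C$ with $a^{ij}D_{ij}\eta\ge-C1_{B_\theta(P)}$, and let $\eta_*$ be the value of $\eta$ on $\{|Y-P|=3/4\}$. The function
\[
\Theta=\frac{c_0}C(\eta-\eta_*)-\frac{e}{2n\lambda}(1-|Y|^2)
\]
is non-positive on $\partial B_1$ and satisfies $a^{ij}D_{ij}\Theta\ge a^{ij}D_{ij}q$. Hence $q(0)\ge\Theta(0)$.
\end{proof}

\begin{lemma}\label{finitetype}
Let $f\ge0$ be smooth near $0\in\R^{n-1}$, with $D^kf(0)\ne0$. There are $\ell_0>0$ and $\theta\in(0,1/4]$ such that the following holds whenever $|\hat y|\le\ell_0$ and $0<\ell\le\ell_0$. The number $f_\ell=\sup_{B_{4\ell}(\hat y)}f$ is at least $\theta\ell^k$, and $f\ge\theta f_\ell$ on a ball of radius $\theta\ell$ whose center lies within $\ell/4$ of $\hat y$.
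\end{lemma}

\begin{proof}
Let $\Pi$ be the Taylor polynomial of degree $k$ of $\xi\mapsto f(\hat y+\ell\xi)$ at $0$, and let $\|\Pi\|=\sup_{B_{1/4}}|\Pi|$. All norms on the polynomials of degree at most $k$ are equivalent. Hence $\|\Pi\|\ge c\ell^k$, and $|\Pi|+|D\Pi|\le C\|\Pi\|$ on $B_4$. In particular $|\Pi|\ge\|\Pi\|/2$ on a ball of fixed radius centered in $\ov B_{1/4}$. Finally, on $B_4$,
\[
|f(\hat y+\ell\xi)-\Pi(\xi)|\le C\ell^{k+1}\le C\ell\|\Pi\| .
\]
The assertions follow if $\ell_0$ is small.
\end{proof}

\begin{lemma}\label{cantor}
Let $\gamma>0$ and $s=1+1/\gamma$. Put $e_\gamma(r)=\exp(-r^{-\gamma})$ for $r>0$, and $e_\gamma(r)=0$ for $r\le0$. Then $e_\gamma\in G^s(\R)$. Moreover there are a compact set $K\subset[0,1]$ of positive measure and a function $f\ge0$ in $G^s(\R)$, vanishing exactly on $K$, with the following properties.
\begin{enumerate}
\item[(i)] Every point of $K$ is the limit of points $\xi_i\notin K$ with $f'(\xi_i)=0$, $f''(\xi_i)\to0$ and $f''(\xi_i)/f(\xi_i)\to-\infty$.
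\item[(ii)] If $\gamma<1$, then $f$ is thick.
\end{enumerate}
\end{lemma}

\begin{proof}
Cauchy's estimate on a disc of center $r>0$ and radius $cr$ gives
\[
|e_\gamma^{(k)}(r)|\le k!\,(cr)^{-k}\exp(-r^{-\gamma}/2)\le C^{k+1}(k!)^s,
\]
uniformly in $r$.

We construct $K$ from $[0,1]$ in steps. At step $i\ge1$, remove from each of the $2^{i-1}$ remaining intervals the concentric open interval of radius $\ell_i=2^{-i-2}i^{-2}$. The total length removed is $\pi^2/24<1/2$. The intervals left after step $i$ have length at most $2^{-i}$.

On each removed interval $(a,b)$ put $f(\xi)=e_\gamma(\xi-a)e_\gamma(b-\xi)$. Outside $(0,1)$ put $f(\xi)=e_\gamma(\dist(\xi,[0,1]))$, and on $K$ put $f=0$. These pieces, extended by zero, are smooth and obey the same Gevrey bounds. Their supports have disjoint interiors, and the lengths of the supports tend to zero. So their sum converges uniformly with all derivatives, and $f\in G^s$.

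At the center of a removed interval of radius $\ell$ we have
\[
f=\exp(-2\ell^{-\gamma}),\qquad f'=0,\qquad f''=-2\gamma(\gamma+1)\ell^{-\gamma-2}f .
\]
This proves (i).

For (ii) note that $f\ge\exp(-2\dist(\cdot,K)^{-\gamma})$. Given $\xi\in\R$ and a small $\delta>0$, choose $i$ with $2^{-i}\le\delta/4<2^{1-i}$. There is a point within $\delta/2$ of $\xi$ whose distance from $K$ is at least $\ell_{i+1}$. Indeed, if $\dist(\xi,K)\ge\delta/4$, take $\xi$ itself. Otherwise take the center of an interval left after step $i$ that comes within $\delta/4$ of $\xi$.

Fix $\gamma'\in(\gamma,1)$. We have $\ell_{i+1}/2\ge c\delta/\log^2(1/\delta)$. So for small $\delta$, on the interval of radius $\ell_{i+1}/2$ about this point,
\[
f\ge\exp\big(-2(\ell_{i+1}/2)^{-\gamma}\big)\ge\exp(-\delta^{-\gamma'}).
\]
Hence $f$ is thick, with $\delta_j=j^{-1/\gamma'}$ and $\theta_j=c(\log j)^{-2}$.
\end{proof}

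\end{document}
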